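# The asymptotic dimension of mapping class groups and the boundary of the curve graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the asymptotic dimension of the mapping class group of a finite-type orientable surface equals its virtual cohomological dimension. We also prove that the Gromov boundary of the curve graph is a Nöbeling space in genus at most three, with any number of punctures. In every genus at least three, its dimension is strictly smaller than the expected value $\operatorname{vcd}-1$.

## 1. Introduction

Let $S=S_{g,p}$ be an orientable surface of genus $g$ with $p$ punctures, and suppose $\xi=3g-3+p\ge1$. Harer [Har] proved that

$$\operatorname{vcd}\operatorname{Mod}(S)=\begin{cases}p-3,&g=0,\\ 4g-5,&p=0,\\ 4g-4+p,&g,p>0.\end{cases}$$

### The group

Bestvina, Bromberg and Fujiwara [BBF] proved that $\operatorname{Mod}(S)$ has finite asymptotic dimension. The best upper bound, due to Behrstock, Hagen and Sisto [BHS1], is quadratic in $\xi$. The virtual cohomological dimension is a lower bound [Dr], and Bell and Fujiwara [BF] proved equality for $g\le2$. Whether equality always holds is asked in [BB] and discussed in [Ham].

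**Theorem A.** $\operatorname{asdim}\operatorname{Mod}(S)=\operatorname{vcd}\operatorname{Mod}(S)$ *for every $S$.*

We deduce this from a general theorem. Throughout, $\|\cdot\|$ is the $\ell^1$-norm on chains.

**Theorem B.** *Let $G$ be a nontrivial group with a finite classifying space and finite asymptotic dimension, and let $n=\operatorname{cd}G$. Then*
$$n\le\operatorname{asdim}G\le n+1.$$
*Let $F_*$ be a resolution of $\mathbb Z$ of length $n$ by finitely generated free $\mathbb ZG$-modules. If there is a constant $K$ with*
$$\|c\|\le K\|\partial c\|\qquad\text{for all }c\in F_n\otimes\mathbb R,\tag{LI}$$
*then $\operatorname{asdim}G=n$.*

### The boundary

Klarreich [Kl] identified the Gromov boundary of the curve complex $\mathcal C(S)$ with the space $\mathcal{EL}(S)$ of ending laminations. Pho-On [Ph] gave an elementary proof. This leaves the question of which topological space $\mathcal{EL}(S)$ is.

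The *Nöbeling space* of dimension $d$ is the set of points of $\mathbb R^{2d+1}$ with at most $d$ rational coordinates. Bestvina and Bromberg asked whether $\mathcal{EL}(S)$ is always a Nöbeling space, and Hensel and Przytycki conjectured that it is (see [Ga]). This was proved for $S_{0,5}$ in [HP] and for all punctured spheres by Gabai [Ga]. These results also cover $S_{1,2}$ and $S_{2,0}$, whose curve complexes are those of punctured spheres.

In general, Gabai proved $\dim\mathcal{EL}(S)\le\operatorname{vcd}$. Hamenstädt [Ham] improved this to $\operatorname{vcd}-1$ and expected that bound to be sharp.

**Theorem C.** *If $g\le3$ and $\xi\ge2$, then $\mathcal{EL}(S_{g,p})$ is homeomorphic to the Nöbeling space of dimension $3g+p-4$.*

**Theorem D.** *If $g\ge3$, then $\dim\mathcal{EL}(S_{g,p})\le4g+p-7$.*

Thus $\dim\mathcal{EL}(S)<\operatorname{vcd}-1$ for every surface of genus at least two other than $S_{2,0}$. We do not determine the homeomorphism type for $g\ge4$. Theorem 7.1 reduces the conjecture in that range to a covering problem for Teichmüller space.

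Sections 2–3 prove Theorems A and B. Sections 4–7 are independent of them and prove Theorems C and D.

## 2. Proof of Theorem B

The lower bound is in [Dr], which also introduced the use of bounded obstruction cocycles in this setting. Our task is to find a bounded integral primitive of the obstruction.

### Chains

Give $G$ a word metric. Let $C_*$ be the oriented chain complex of the full simplex on $G$. Let $C_*(R)$ be the subcomplex spanned by simplices of diameter at most $R$.

Since $G$ is torsion-free, $C_*$ is a free resolution of $\mathbb Z$. Choose equivariant augmentation-preserving chain maps $s:C_*\to F_*$ and $t:F_*\to C_*$, and an equivariant homotopy $H$ with
$$1-ts=\partial H+H\partial .$$
If $e$ is a $\mathbb ZG$-basis element of $F_*$, we regard $\gamma e$ as located at $\gamma\in G$. On finitely many orbits of basis elements, an equivariant map has bounded norm and moves supports a bounded distance.

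Suppose that $a$ maps $G$ to the finitely supported probability vectors on a set $V$. Then
$$a_*[x_0,\dots,x_j]=a(x_0)\wedge\dots\wedge a(x_j)$$
is a chain map to the real chains of the full simplex on $V$. If $a$ is $\varepsilon$-Lipschitz, subtracting $a(x_0)$ from the other factors gives
$$\|a_*\tau\|\le(\varepsilon\operatorname{diam}\tau)^j.\tag{1}$$
Fix a total order on $G$. For two such maps $a,b$, the prism operator
$$\Pi[x_0<\dots<x_j]=\sum_i(-1)^i\,a(x_0)\wedge\dots\wedge a(x_i)\wedge b(x_i)\wedge\dots\wedge b(x_j)$$
satisfies
$$b_*-a_*=\partial\Pi+\Pi\partial,\qquad \|\Pi\tau\|\le j+1.\tag{2}$$

### The reduction

Give simplicial complexes the $\ell^1$-metric in barycentric coordinates. A map to a complex is *cobounded* if the preimages of open vertex stars are uniformly bounded. Recall [BD] that $\operatorname{asdim}G\le k$ if and only if $G$ has cobounded maps to $k$-dimensional complexes with arbitrarily small Lipschitz constant.

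Assume that $\operatorname{asdim}G\le k$, and that either $k>n+1$, or $k=n+1$ and (LI) holds. We show that $\operatorname{asdim}G\le k-1$. Descending induction then proves the theorem.

Fix $L$, and choose a cobounded $1/L$-Lipschitz map $q:G\to P$ with $\dim P\le k$. We may assume that $P$ is the union of the carrier simplices of the points $q(x)$. For each vertex $u$ of $P$, choose $x_u\in G$ with $q_u(x_u)>0$. For some $R$, the map $u\mapsto x_u$ sends each simplex to a set of diameter at most $R$. Choose $R'\ge R$ such that $t(F_*)\subset C_*(R')$ and $H(C_j(R))\subset C_{j+1}(R')$ for $j\le k$.

Now choose a cobounded $\varepsilon$-Lipschitz map $f:G\to N$ with $\dim N\le k$. The number $\varepsilon$ is chosen last, and is small compared with everything else.

**Step 1: the obstruction.** Put $\alpha=1/(2k+2)$. Define $\varphi(x)$ by subtracting $\alpha$ from each coordinate of $f(x)$, taking positive parts, and normalizing. The map $\varphi$ is $4\varepsilon$-Lipschitz, and
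$$\operatorname{supp}\varphi(y)\subset\operatorname{supp}f(x)\quad\text{whenever }d(x,y)<\alpha/\varepsilon.\tag{3}$$
Choose a vertex $v(x)\in\operatorname{supp}\varphi(x)$ for each $x$. By (3), the maps $v_*$ and $\varphi_*$, and the prism operator $\Pi$ from $\varphi$ to $v$, take $C_*(R')$ into chains of $N$.

Fix an oriented $k$-simplex $\sigma$ of $N$. Let $o$, $\omega$ and $\kappa$ be the cochains on $C_*(R')$ that record the coefficient of $\sigma$ in $v_*$, $\varphi_*$ and $\Pi$. Their degrees are $k$, $k$ and $k-1$, and $o$ is integral. Since $N$ has no $(k+1)$-simplices, (1) and (2) give
$$\delta o=0,\qquad o=\omega+\delta\kappa,\qquad|\omega|\le(4\varepsilon R')^k,\qquad|\kappa|\le k.$$
All three cochains are supported in
$$Z_\sigma=\{x: f_u(x)\ge\alpha/2\text{ for every vertex }u\text{ of }\sigma\}.$$
The open $\alpha/(2\varepsilon)$-neighborhood of $Z_\sigma$ lies in $Z_\sigma^+=f^{-1}(\operatorname{int}\sigma)$. The sets $Z_\sigma^+$ are pairwise disjoint.

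**Step 2: a bounded integral primitive.** Since $s=0$ in degree $k$, we have $o=\delta(oH)$ on $C_k(R)$. On $C_{k-1}(R)$,
$$oH=\omega H+\kappa\partial H=\omega H+\kappa-\kappa ts-\delta(\kappa H).\tag{4}$$

We claim that there are real cochains $\eta,\zeta$ on $C_*(R)$ with
$$\kappa ts=\delta\eta+\zeta,\qquad|\zeta|\le1,\tag{5}$$
supported within a distance of $Z_\sigma$ that is independent of $\varepsilon$ and $\sigma$.

If $k>n+1$, then $\kappa ts=0$ and there is nothing to prove. If $k=n+1$, put $\theta=\kappa t$. This is a cochain on $F_n$, bounded by $k\|t\|$ and supported near $Z_\sigma$. By (LI) and the Hahn–Banach theorem, $\theta=\delta\eta_0$ with $|\eta_0|\le Kk\|t\|$.

Let $\chi:G\to[0,1]$ be $1/w$-Lipschitz, equal to $1$ on the support of $\theta$, and zero outside the $w$-neighborhood of that support. Then $|\theta-\delta(\chi\eta_0)|\le C/w$, where $C$ is independent of $\varepsilon$ and $\sigma$. Set
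$$\eta=(\chi\eta_0)s,\qquad\zeta=(\theta-\delta(\chi\eta_0))s.$$
Since $s$ is bounded on $C_n(R)$, a sufficiently large $w$, independent of $\varepsilon$, gives (5).

Write $\kappa H+\eta=I+J$, where $I$ is the integral cochain obtained by rounding toward zero. Thus $|J|<1$. Put $\beta_\sigma=oH+\delta I$. This cochain is integral, and $\delta\beta_\sigma=o$. By (4) and (5),
$$\beta_\sigma=\omega H+\kappa-\zeta-\delta J.$$
For small $\varepsilon$ we have $|\omega H|\le1$, so
$$|\beta_\sigma|\le2k+2.$$
Moreover, for small $\varepsilon$, a simplex of diameter at most $R$ that has a face on which $\beta_\sigma\neq0$ has all its vertices in $Z_\sigma^+$.

**Step 3: removing the top simplices.** Pull these cochains back to $P$. By (3), $u\mapsto v(x_u)$ defines a simplicial map $b_0:P\to N$. We modify it to a map $b:P\to N^{(k-1)}$, leaving it unchanged on $P^{(k-2)}$.

For a $(k-1)$-simplex $\tau$, at most one $\sigma$ has $\beta_\sigma(\tau)\ne0$. If there is such a $\sigma$, then $b_0(\tau)\subset\partial\sigma$. In that case, change $b_0|_\tau$ relative to $\partial\tau$ by the element $-\beta_\sigma(\tau)$ of $\pi_{k-1}(\partial\sigma)=\mathbb Z$.

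Now let $\rho$ be a $k$-simplex. If none of its faces was changed, then $o(\rho)=0$ for every $\sigma$. Hence $b_0(\rho)\subset N^{(k-1)}$, and we keep $b_0$ on $\rho$. Otherwise the points $x_u$, $u\in\rho$, lie in $Z_\sigma^+$ for a unique $\sigma$. The new map sends $\partial\rho$ to $\partial\sigma$ with degree $o(\rho)-\beta_\sigma(\partial\rho)=0$, so it extends to a map $\rho\to\partial\sigma$.

Since $|\beta_\sigma|\le2k+2$, these extension problems belong to a finite list that depends only on $k$. Using fixed PL solutions makes $b$ Lipschitz on each simplex, with a constant $C(k)\ge1$.

If $y,y'\in P$ have intersecting carriers, their normalized coordinatewise minimum lies in both carriers and is within $\|y-y'\|$ of each point. If the carriers are disjoint, then $\|y-y'\|=2$. Hence $b$ is $2C(k)$-Lipschitz on all of $P$.

Finally, $bq(x)$ lies in the carrier of $f(x_u)$ for any $u\in\operatorname{supp}q(x)$, so $bq$ is cobounded. Its Lipschitz constant is at most $2C(k)/L$, and $L$ was arbitrary. ∎

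## 3. Proof of Theorem A

By [BF] we may assume $g\ge3$. Let $G$ be a torsion-free subgroup of finite index in $\operatorname{Mod}(S)$. It has a finite classifying space [Iv], and $n=\operatorname{cd}G>\xi$. By Theorem B it suffices to prove (LI).

This is an isoperimetric inequality above the rank. Compare Wenger [We] and, for Hadamard spaces, Peteranderl [Pe]. We give a direct proof from two known facts.

**(a)** $G$ has finite Assouad–Nagata dimension [Hu]. Partitions of unity therefore give, for every $L\ge1$, a $C/L$-Lipschitz map $\varphi$ from $G$ to probability vectors on $G$, with $\operatorname{supp}\varphi(x)\subset B(x,CL)$.

**(b)** Each set $A\subset G$ with at most $n+1$ points has a hull $\operatorname{hull}(A)\supset A$. Hulls are equivariant and monotone in $A$, and have diameter at most $C(1+\operatorname{diam}A)$. Each hull is quasi-isometric, with uniform constants, to a CAT(0) cube complex of dimension at most $\xi$ [BHS2, Theorem 2.1].

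**Lemma 3.1.** *For all $j$ and $R$ there are $R'$ and $C'$ with the following property. Let $A$ be as in (b), and let $z\in C_j(R)$ be a reduced cycle supported within $R$ of $\operatorname{hull}(A)$. Then $z=\partial c$ for some $c\in C_{j+1}(R')$ supported within $R'$ of $\operatorname{hull}(A)$, with*
$$\|c\|\le C'(1+\operatorname{diam}A)\|z\|.$$
*If $j\ge\xi$, one can arrange $\|c\|\le C'\|z\|$.*

*Proof.* Let $Y$ be the cube complex in (b), and choose quasi-inverse quasi-isometries between its vertex set and the neighborhood of the hull. Extend them inductively to chain maps, as follows.

A simplex of diameter at most $R$ is sent to a cubical chain in the convex hull of the images of its vertices. This convex hull is contractible and has boundedly many hyperplanes, so the chain can be chosen with bounded norm. A cube is sent to a chain in the full simplex on the images of its vertices.

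By coning, the composite of these chain maps is homotopic to the identity through a homotopy of bounded norm and displacement. It therefore suffices to fill the image $z'$ of $z$ in $Y$.

If $j\ge\xi$, then $z'=0$, because $Y$ is contractible and $\dim Y\le\xi$. In general, take a finite convex subcomplex containing $z'$. Collapse it to a base vertex by repeatedly pushing a minimal halfspace that misses the base vertex across its hyperplane. Each cube moves at most once for each hyperplane separating it from the base vertex. This gives a filling of norm at most $\operatorname{diam}(Y^{(1)})\|z'\|$. ∎

Apply the lemma inductively to representatives of the orbits of simplices. We obtain an equivariant chain map $s':C_*\to C_*(R_0)$ in degrees at most $n$, for some fixed $R_0$. It is the identity on vertices, and $s'\tau$ is supported uniformly near $\operatorname{hull}(\tau)$. For a $j$-simplex with $1\le j<n$ we have $\|s'\tau\|\le C(\operatorname{diam}\tau)^j$. Since $n-1\ge\xi$, the last step costs only a constant factor.

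Put $s_1=ss'$ in degrees at most $n$, and $s_1=0$ in higher degrees. This is a chain map $C_*\to F_*$, because $\partial$ is injective on $F_n$. It satisfies
$$\|s_1\tau\|\le C(\operatorname{diam}\tau)^{n-1}\qquad\text{for every $n$-simplex }\tau.\tag{6}$$

Choose an equivariant homotopy $h$ with $s_1t-1=\partial h+h\partial$. Take $\varphi$ from (a), and let $\Pi$ be the prism operator from the identity to $\varphi$. Since $F_{n+1}=0$, every $c\in F_n\otimes\mathbb R$ satisfies
$$s_1\varphi_*tc-c=(s_1\Pi t+h)\,\partial c.$$
By (1), the chain $\varphi_*tc$ has norm at most $CL^{-n}\|c\|$. Its simplices have diameter at most $CL$. So (6) gives $\|s_1\varphi_*tc\|\le CL^{-1}\|c\|$, with $C$ independent of $L$.

Fix $L$ so that this bound is at most $\|c\|/2$. For this $L$ the operator $s_1\Pi t+h$ is bounded, and (LI) follows. ∎

## 4. Covers of Teichmüller space

From now on $\xi\ge2$. Let $T=T(S)$ be Teichmüller space, a manifold of dimension $2\xi$. For $X\in T$, let $\pi(X)$ be a shortest curve on $X$.

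A family of subsets of $T$ is *small* if their images under $\pi$ have uniformly bounded diameter in the curve graph. A function from a space to a graph has *oscillation at most $r$* if every point has a neighborhood whose image has diameter at most $r$.

**Definition.** Let $w(S)$ be the least $m$ such that $T$ has a small open cover of multiplicity at most $m+1$.

We use the following facts.

**(T1)** The map $\pi$ is coarsely Lipschitz and coarsely equivariant. Any curve of bounded length on $X$ is boundedly close to $\pi(X)$. Teichmüller geodesics project to uniform unparametrized quasigeodesics in the hyperbolic graph $\mathcal C(S)^{(1)}$ [MM1]. Coning along geodesics therefore contracts the members of a small family inside the members of another small family.

**(T2)** Fix a sufficiently small $\epsilon>0$. The sets $T_c=\{\ell_c<\epsilon\}$ are Weil–Petersson convex [Wo]. Their union, the *thin part*, is homotopy equivalent to their nerve $\mathcal C(S)$. This complex is simply connected if $\xi\ge3$ [Har]. The complementary *thick part* is a contractible cocompact manifold with boundary [Iv].

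**(T3)** There is a vector field $V$ on $T$, invariant under the extended mapping class group, with $V(\log\ell_c)=-1$ whenever $\ell_c<2\epsilon$. Indeed, such fields exist locally in Fenchel–Nielsen coordinates, and they can be patched and averaged.

On the closed thin part, the forward flow of $V$ is a proper homotopy with parameter in $[0,\infty)$. The backward flow retracts $T$ equivariantly onto the thick part. Both have small tracks, since a short curve stays short.

Fix a smooth triangulation of $T$ that is invariant under the extended mapping class group. We take its simplices to have Teichmüller diameter at most $1$, and fixed sets to be subcomplexes. Cochains of degree $j$ on the dual cell complex are then the same as locally finite simplicial chains of degree $2\xi-j$.

Also fix a torsion-free subgroup $G$ of finite index in $\operatorname{Mod}(S)$, and put $n=\operatorname{cd}G$. There is a contractible $n$-dimensional simplicial complex $E$ on which $G$ acts freely and cocompactly. For $p>0$ this is Harer's spine [Har]. For $p=0$ it exists because $n\ge3$ [Brw, VIII.7].

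**Lemma 4.1.** $w(S)\le\operatorname{vcd}\operatorname{Mod}(S)$.

*Proof.* Retract $T$ to the thick part using (T3), and map the thick part equivariantly to $E$. By cocompactness, the preimages of the open vertex stars form a small family. ∎

Fix a base curve $o$. Let $\rho$ be a visual metric on $\mathcal{EL}=\mathcal{EL}(S)$, comparable to $a^{-(\lambda|\lambda')_o}$ for some $a>1$. Let $\lambda[R]$ denote a curve at distance approximately $R$ from $o$ on a uniform quasigeodesic ray from $o$ to $\lambda$. The function $(\lambda,R)\mapsto\lambda[R]$ has bounded oscillation.

**Proposition 4.2.** $\dim\mathcal{EL}(S)\le w(S)-1$.

*Proof.* Let $\mathcal U$ be an open cover of $\mathcal{EL}\times[0,1]$. Choose a $1$-Lipschitz function $e:\mathcal{EL}\to(0,1]$ such that, in the maximum metric, each ball $B((\lambda,s),e(\lambda))$ lies in a member of $\mathcal U$. For a large constant $A$, put
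$$R(\lambda)=A/e(\lambda),\qquad x(\lambda,s)=\lambda[(1+s)R(\lambda)].$$

The space $\mathcal{EL}\times[0,1]$ is finite-dimensional [Ga]. It therefore has an open cover of bounded multiplicity on whose members $x$ has bounded diameter. Map the nerve of this cover to $T$, one skeleton at a time, using (T1). This produces a continuous map $F:\mathcal{EL}\times[0,1]\to T$ with $d(\pi F,x)\le K$, where $K$ is independent of $A$.

Take a small cover of $T$ of multiplicity $w(S)+1$. Suppose that $F(\lambda,s)$ and $F(\lambda',s')$ lie in one member. Then, with constants independent of $A$,
$$\rho(\lambda,\lambda')\le Ca^{-R(\lambda)},\qquad|(1+s)R(\lambda)-(1+s')R(\lambda')|\le C.$$
For large $A$, the first inequality gives $\rho(\lambda,\lambda')\le e(\lambda)^2/(2A)$, and hence $|R(\lambda)-R(\lambda')|\le1$. The second then gives $|s-s'|\le(C+2)/R(\lambda)<e(\lambda)$.

So the pulled-back cover refines $\mathcal U$, and $\dim(\mathcal{EL}\times[0,1])\le w(S)$. By Morita's theorem [Mo], $\dim(Z\times[0,1])=\dim Z+1$ for every nonempty metrizable space $Z$. ∎

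## 5. Adding a puncture

Puncturing a closed surface raises the virtual cohomological dimension by two. We show that it raises $w$ by at most one.

**Proposition 5.1.** *If $g\ge2$, then $w(S_{g,p+1})\le w(S_{g,p})+1$.*

*Proof.* Write $S=S_{g,p}$ and $S'=S_{g,p+1}$. By the Bers fibration, a point of $T(S')$ is a pair $(X,z)$, with $X\in T(S)$ and $z$ in the universal cover $\widetilde X$.

**Step 1: a graph over $\mathcal C(S)$.** As in [KLS], consider pairs $(c,\Omega)$, where $c$ is a curve on $S$ and $\Omega$ is a component of the complement of its geodesic lifts in $\widetilde X$. The regions, and whether their closures meet, are determined by the cyclic order at infinity. They are therefore independent of $X$.

Let $\Gamma$ be the graph on these pairs in which two pairs are adjacent when their curves are equal or disjoint and the closures of their regions meet. Placing the puncture in $\Omega$ turns $c$ into a curve on $S'$. This defines a $1$-Lipschitz map $\Gamma\to\mathcal C(S')$.

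Choosing regions whose closures contain a common point, along a path from $c$ to $c'$, shows that
$$\overline\Omega\cap\overline{\Omega'}\ne\varnothing\ \Longrightarrow\ d_\Gamma\big((c,\Omega),(c',\Omega')\big)\le d(c,c')+1.\tag{7}$$

Define $\pi'(X,z)=(\pi(X),\Omega)$, where $z\in\overline\Omega$. By (7), $\pi'$ has bounded oscillation. One half of the standard collar of $\pi(X)$ misses the puncture and has modulus bounded below. Hence the image of $\pi'(X,z)$ in $\mathcal C(S')$ is boundedly close to $\pi(X,z)$. It thus suffices to cover $T(S')$ by sets whose $\pi'$-images are uniformly bounded in $\Gamma$.

**Step 2: the fibers have asymptotic dimension at most one.** Fix a curve $c_0$. Let $\Gamma_r$ be the graph on the pairs with $d(c,c_0)\le r$, where two pairs are adjacent whenever the closures of their regions meet. The pairs with $c=c_0$ span the tree dual to the lifts of $c_0$. Every vertex of $\Gamma_r$ is within distance $1$ of this tree.

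The closed regions along a path in $\Gamma_r$ have connected union. So a path between two vertices of the tree crosses every lift of $c_0$ that separates them. It therefore passes within distance $1$ of every vertex of the tree path between them.

Applied to a geodesic of $\Gamma_r$, this shows that the geodesic and the tree path are at uniformly bounded Hausdorff distance. Hence every path with the same endpoints passes uniformly close to the midpoint of the geodesic. By Manning's bottleneck criterion [Ma, Theorem 4.6], $\Gamma_r$ is quasi-isometric to a tree, with constants independent of $c_0$.

By (7), $d_\Gamma\le(2r+1)d_{\Gamma_r}$. Conversely, vertices of $\Gamma_r$ at $\Gamma$-distance at most $D$ are at distance at most $D$ in $\Gamma_{r+D}$. Trees have asymptotic dimension at most one, so we obtain the following.

> For all $r,D$ there is $D'$ such that the part of $\Gamma$ over any $r$-ball has a $D'$-bounded cover of multiplicity at most two, in which every $D$-bounded subset lies in one member.

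**Step 3: gluing.** This is a topological version of the Hurewicz argument for asymptotic dimension (see [BD]). Recall that an open cover of a metrizable space with multiplicity $m+1$ can be refined by $m+1$ families, each consisting of disjoint open sets.

Let $m=w(S)$, and cover $T(S)$ by small families $\mathcal U_0,\dots,\mathcal U_m$ of disjoint open sets. Let $B_U\subset T(S')$ be the preimage of $U$, and put $B_j=\bigcup_{U\in\mathcal U_j}B_U$. Here "bounded" will refer to $\pi'$.

Pull back the covers of Step 2 to the sets $B_U$ and take interiors. For any sufficiently large $D$, this gives a bounded open cover $\mathcal B$ of $B_j$ of multiplicity at most two. Every $D$-bounded open subset of any $B_U$ lies in a member of $\mathcal B$.

We show by induction that $B_0\cup\dots\cup B_j$ has a bounded open cover of multiplicity at most $j+2$. The case $j=0$ has just been done.

For the inductive step, cover $A=B_0\cup\dots\cup B_{j-1}$ by $D$-bounded families $\mathcal A_0,\dots,\mathcal A_j$ of disjoint open sets. For $V\in\mathcal A_i$ and $U\in\mathcal U_j$, assign $V\cap B_U$ to one member of $\mathcal B$ containing it. Choose a continuous function $u:A\cup B_j\to[0,1]$ that equals $0$ off $B_j$ and $1$ off $A$. Choose disjoint intervals $(a_i,b_i)\subset(0,1/2)$ for $0\le i\le j$. The new cover consists of:

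* the sets $V\cap\{u<b_i\}$, for $V\in\mathcal A_i$;
* for each $W\in\mathcal B$, the union of $W\cap\{u>1/2\}$ with all the sets $V\cap B_U\cap\{u>a_i\}$ for which $V\in\mathcal A_i$ and $V\cap B_U$ is assigned to $W$.

These sets are open and bounded, and they cover $A\cup B_j$. Where $u>1/2$, the multiplicity is at most two. Elsewhere each index $i$ contributes at most one set, except that the index with $u\in(a_i,b_i)$ may contribute two. This completes the induction, and the case $j=m$ proves the proposition. ∎

## 6. Closed surfaces

**Proposition 6.1.** *If $g\ge3$, then $w(S_{g,0})\le4g-6$.*

The idea is that the top compactly supported cohomology of $E$ is generated by duals of cycles that lie in loci of real algebraic curves. These loci are contractible and have bounded image in the curve graph.

*Proof.* Here $n=4g-5$ and $\xi=3g-3$.

**Step 1: the real locus.** Realize $S$ as the curve $y^2=\prod_{i=1}^{2g+2}(x-a_i)$, with real $a_1<\dots<a_{2g+2}$. Let $\sigma$ be complex conjugation. The preimages $x_i$ of the intervals $[a_i,a_{i+1}]$, for $1\le i\le2g$, form a *chain*: consecutive curves meet once, and the others are disjoint. Each $x_i$ is $\sigma$-invariant.

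Let $L\subset T$ be the fixed set of $\sigma$. It is the Teichmüller space of $S/\sigma$, a sphere with $g+1$ geodesic boundary components of arbitrary lengths. Thus $L\cong\mathbb R^\xi$.

The set $\pi(L)$ is bounded. To see this, let $X\in L$. If the $1$-neighborhood of the boundary of $X/\sigma$ is an embedded collar, the area bounds the length of the boundary. Otherwise there is an essential simple arc of length at most $2$. Its double has length at most $4$ and meets the fixed multicurve of $\sigma$ twice. In both cases (T1) applies.

**Step 2: the Steinberg generator lies in $L$.** Broaddus [Bro, Theorem 4.2] (see also [CFP]) proved that $\mathrm{St}=\widetilde H_{2g-2}(\mathcal C(S))$ is generated as a $\operatorname{Mod}(S)$-module by the following sphere $\Sigma$.

Represent the chain by loops $\alpha_1,\dots,\alpha_{2g}$ that are disjoint away from a common base point, where $\alpha_i$ and $\alpha_j$ cross exactly when $|i-j|=1$. The vertices of the barycentric subdivision of $\partial\Delta^{2g-1}$ are the nonempty proper subsets $I\subset\{1,\dots,2g\}$. The map $\Sigma$ sends $I$ to the multicurve formed by the essential boundary components of a neighborhood of $\bigcup_{i\in I}\alpha_i$.

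Let $\mathcal C_I$ be the full subcomplex on the curves that have zero intersection with every $x_i$, $i\in I$. Put $T_I=\bigcup_{c\in\mathcal C_I}T_c$. Viewed in the thin part by (T2), $\Sigma$ sends the simplex $I_0\subset\dots\subset I_k$ into $T_{I_0}$.

Both $T_I$ and $L\cap T_I$ are contractible. Indeed, let $b$ be a boundary curve of the subsurface filled by $\{x_i:i\in I\}$. The nerve $\mathcal C_I$ of the cover of $T_I$ is a cone with apex $b$. For $L\cap T_I$, note that the sets $L\cap T_c$ are convex. A finite collection of them, indexed by a set $s$ of curves, intersects exactly when $s\cup\sigma s$ is a multicurve. For the "if" direction, choose $X$ on which $s\cup\sigma s$ is short and take the Weil–Petersson midpoint of $X$ and $\sigma X$. The subsurface is $\sigma$-invariant, so this nerve is also a cone with apex $b$.

By the carrier lemma, $\Sigma$ is homotopic in the thin part to a sphere in the thin part of $L$.

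**Step 3: locally finite fillings.** Fill this sphere by a ball in $L$, and attach the forward flow of the sphere from (T3). The result is a proper map $\mathbb R^{2g-1}\to L$. Simplicial approximation gives a locally finite $(2g-1)$-cycle $D$ in $L$ whose support meets every thick part in a compact set. In particular, the translates $hD$, $h\in\operatorname{Mod}(S)$, form a locally finite family.

Since $g\ge3$, we have $2g-1<\xi$. Hence $hD=\partial B_h$ for some locally finite chain $B_h$ in $hL\cong\mathbb R^\xi$.

The family $(B_h)$ can be chosen locally finite. The distinct translates of $L$ form a locally finite family, because the action is proper. Within one translate, the cycles $hD$ leave every compact set. Their fillings can be chosen to do the same, because the complement of an open ball in $\mathbb R^\xi$ has zero locally finite homology.

**Step 4: splitting the top boundary map.** Choose an equivariant cellular map from $E$ to the dual cell complex of $T$. We use it to define small families in $E$. The chains $hD$ and $B_h$ pull back to cochains $u_h$ and $\beta_h$ on $E$, of degrees $n$ and $n-1$. With suitable signs, $\delta\beta_h=u_h$.

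Each $u_h$ has finite support, and $u_{\gamma h}=\gamma u_h$ for $\gamma\in G$. The family $(\beta_h)$ is locally finite, and the support of $\beta_h$ projects uniformly close to $h\cdot o$.

Poincaré–Lefschetz duality for the thick part identifies $H^n_c(E)$ with $\mathrm{St}$, and sends $[u_h]$ to $\pm h[\Sigma]$. So the classes $[u_h]$ generate $H^n_c(E)$. For a representative $e$ of each $G$-orbit of $n$-simplices, write its indicator cochain as a finite sum
$$\mathbf 1_e=\sum_ja_ju_{h_j}+\delta f,$$
with $f$ finitely supported. For $\gamma\in G$ put $\eta_{\gamma e}=\sum_ja_j\beta_{\gamma h_j}+\gamma f$.

Now $\delta\eta_e=\mathbf 1_e$ for every $n$-simplex $e$, and the supports of the $\eta_e$ form a small, locally finite family. Therefore
$$Q\tau=\sum_e\eta_e(\tau)\,e$$
defines a homomorphism $Q:C_{n-1}(E)\to C_n(E)$ with $Q\partial=1$. The sets $\tau\cup\operatorname{supp}Q\tau$ form a small family.

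**Step 5: the cover.** For large $r$, consider the complex whose simplices are the finite sets of vertices of $E$ with projection of diameter at most $r$. Let $N$ be its $(n-1)$-skeleton. Map $E^{(n-2)}$ to $N$ by the identity.

Map each $(n-1)$-simplex $\tau$ to a disc with the same boundary that represents the chain $\tau-\partial Q\tau$. By the Hurewicz theorem, such a disc exists in the $(n-1)$-skeleton of the full simplex on the vertices of $\tau$ and $Q\tau$.

The boundary of an $n$-simplex $e$ now maps into the $(n-1)$-skeleton of a full simplex whose vertex set has uniformly bounded projection. It represents the cycle $\partial e-\partial Q\partial e=0$. That skeleton is $(n-2)$-connected, so the map extends over $e$ inside it.

Compose this map $E\to N$ with the map $T\to E$ of Lemma 4.1. The preimages of the open vertex stars form a small cover of multiplicity at most $n$. ∎

**Proof of Theorem D.** Propositions 5.1 and 6.1 give $w(S_{g,p})\le4g+p-6$. Now apply Proposition 4.2. ∎

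## 7. Nöbeling spaces

We have $w(S)\le\xi$ whenever $g\le3$. For $g\le1$ and for $S_{2,0}$ this is Lemma 4.1. For $S_{3,0}$ it is Proposition 6.1. The remaining cases follow from Proposition 5.1. Theorem C is therefore a consequence of the following statement, which holds in every genus.

**Theorem 7.1.** *If $w(S)\le\xi$, then $\mathcal{EL}(S)$ is the Nöbeling space of dimension $d=\xi-1$.*

A space $Z$ has the *locally finite $d$-discs property* if, for every open cover $\mathcal U$ and every sequence of maps $f_i:B^d\to Z$, there are maps $f_i'$, $\mathcal U$-close to $f_i$, whose images form a locally finite family. We use three known results.

**(N1)** A Polish space of dimension $d$ that is $(d-1)$-connected, locally $(d-1)$-connected, and has the locally finite $d$-discs property is the $d$-dimensional Nöbeling space. This is the theorem of Ageev, Levin and Nagórko [Na], in the form used in [HP] and [Ga].

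**(N2)** $\mathcal{EL}$ is Polish, $(d-1)$-connected and locally $(d-1)$-connected. If $\lambda_i\to\lambda$ in $\mathcal{EL}$, then projective measures on the $\lambda_i$ accumulate only on measures supported on $\lambda$ [Ga].

**(N3)** We need Gabai's approximation lemma ([Ga], §13 of the arXiv version) in the following weak form. Let $h:B^d\to\mathcal{PML}$ be a generic PL map; such maps are dense. For every $\varepsilon>0$ there is a map $f:B^d\to\mathcal{EL}$ with this property: for each $t$ there is $t'$ within $\varepsilon$ of $t$ such that $f(t)$ and the support of $h(t')$ have a pair of $\varepsilon$-close tangent lines.

The main task is the discs property. We first push discs to infinity in $T$ while moving them only a bounded distance in the curve graph.

**Lemma 7.2.** *Suppose $w(S)\le\xi$. For each $r$ there is $K$ with the following property. If $x:B^d\to\mathcal C(S)^{(0)}$ has oscillation at most $r$ and $D\subset T$ is compact, then there is a continuous map $F:B^d\to T\setminus D$ with $d(\pi F,x)\le K$.*

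*Proof.* Put $T(c,r)=\{X:d(\pi X,c)\le r\}$. Say that $\widetilde H_i$ or $\pi_i$ *vanishes at infinity* if for each $r$ there is $r'$ with the following property: for every $c$ and every compact $D$, there is a compact $D'\supset D$ such that the inclusion
$$T(c,r)\setminus D'\longrightarrow T(c,r')\setminus D\tag{8}$$
is trivial on that functor.

*Homology vanishes at infinity in degrees $i\le\xi-2$.* Map $T$ to the nerve of a small cover of multiplicity $\xi+1$, and map the nerve back to $T$ using (T1). On the chains of the dual cell complex, the composite induces a chain map that is zero above degree $\xi$. By (T1), it is chain homotopic to the identity through a homotopy that moves supports a bounded distance in $\mathcal C(S)$.

Transposing this homotopy gives an operator $\Theta$ on locally finite simplicial chains with
$$1=\partial\Theta+\Theta\partial\qquad\text{in degrees less than }\xi.$$
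It moves supports a bounded distance in $\mathcal C(S)$. Because it is the transpose of a map of finite chains, it takes chains that miss a sufficiently large compact set to chains that miss $D$.

Let $z$ be a finite reduced $i$-cycle in $T(c,r)\setminus D'$. After enlarging the constants, we may take it to be simplicial. By (T1), $z=\partial b$ for a finite chain $b$ in some $T(c,r_1)$. Then $b=\partial\Theta b+\Theta z$. Let $u$ be the finite part of $\Theta b$ consisting of the simplices that meet $D$. The finite chain
$$b-\partial u=\partial(\Theta b-u)+\Theta z$$
has boundary $z$, and it misses $D$ when $D'$ is large.

*If $\xi\ge3$, then $\pi_1$ vanishes at infinity.* By (T2), $T$ is $2$-connected relative to its thin part. So $T^{(2)}$ can be homotoped $G$-equivariantly into the thin part, moving only finitely many orbits of simplices. Following this by the flow (T3) gives a proper homotopy $T^{(2)}\times[0,\infty)\to T$ with small tracks.

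A simplicial loop in $T(c,r)\setminus D'$ bounds a disc in $T^{(2)}\cap T(c,r_1)$. If $D'$ is large, the whole track of the loop misses $D$. At a sufficiently late time, the image of the disc also misses $D$. Together these give the required null-homotopy.

*Homotopy vanishes at infinity in degrees $i\le\xi-2$.* This is Ferry's eventual Hurewicz argument [Fe]. Replace spaces by their singular complexes. Call a map *$j$-trivial* if it factors up to homotopy through a $j$-connected complex. A map that is trivial on $\widetilde H_0$ and on $\pi_1$ is $1$-trivial.

Consider three consecutive maps. Suppose that the outer two factor through $j$-connected complexes $Y$ and $Y'$, where $j\ge1$, and that the middle one is zero on $H_{j+1}$. By the Hurewicz theorem, $Y\to Y'$ is zero on $\pi_{j+1}$. So the composite is $(j+1)$-trivial. Composing boundedly many inclusions of the form (8) proves the claim.

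*Construction of $F$.* Triangulate $B^d$ so that $x$ has diameter at most $r$ on each simplex. By the vanishing just proved, we can choose radii $r_0\le\dots\le r_d$, depending only on $r$, and compact sets $D_0\supset\dots\supset D_d=D$, for which the following induction works. Send each vertex $t$ to a point outside $D_0$ on which $x(t)$ is very short. Then extend over skeleta, sending a $j$-simplex with vertex $t$ into $T(x(t),r_j)\setminus D_j$. Only spheres of dimension at most $d-1=\xi-2$ need to be filled. ∎

Let $Z(c,r)\subset\mathcal{PML}$ be the set of endpoints of sequences of at most $r$ steps that start at the curve $c$ and in which consecutive terms have zero intersection number. This set is compact and contains all curves within distance $r$ of $c$. It contains no measure supported on an ending lamination.

**Lemma 7.3.** *If projective measures on ending laminations $\lambda_j$ converge to a point of $Z(c,r)$, then*
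$$\liminf_j\,(\lambda_j|c)_o\ge d(o,c)-K(r).$$

*Proof.* Choose a minimal component of each term of the sequence joining $c$ to the limit. Consecutive components are equal or disjoint. Let $\nu$ be the last one, and let $Y$ be the proper subsurface it fills, taken to be an annulus if $\nu$ is a curve. Then $d(c,\partial Y)\le r$.

If $o$ does not cut $Y$, the conclusion is trivial. Otherwise $d_Y(o,\lambda_j)\to\infty$, since every Hausdorff limit of the $\lambda_j$ contains $\nu$. By the bounded geodesic image theorem [MM2], for large $j$ the rays from $o$ to $\lambda_j$ pass uniformly close to $\partial Y$. ∎

**Lemma 7.4.** *Suppose $w(S)\le\xi$. For each $r$ there is $K$ with the following property. If $x:B^d\to\mathcal C(S)^{(0)}$ has oscillation at most $r$ and $\delta>0$, then there is a map $f:B^d\to\mathcal{EL}$ such that, for all $t$:*

1. $(f(t)|x(t))_o\ge d(o,x(t))-K$;
2. *every projective measure on $f(t)$ is within $\delta$ of $Z(o,d(o,x(t))+K)$.*

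*Proof.* Lemma 7.2 gives maps $F_j:B^d\to T$ whose images leave every compact set, with $d(\pi F_j,x)\le K_0$. Thurston's compactification $T\cup\mathcal{PML}$ is a closed ball. So there are generic PL maps $h_j:B^d\to\mathcal{PML}$ whose uniform distance from $F_j$ in this ball tends to zero. Apply (N3) to $h_j$, with $\varepsilon=1/j$, to obtain $f_j$.

Suppose that $t_j\to t$ and that measures on $f_j(t_j)$ converge to $m\in\mathcal{PML}$. Let $t_j'$ be the points given by (N3). After passing to a subsequence, $F_j(t_j')$ and $h_j(t_j')$ have a common limit $m_0$, and the curves $\pi F_j(t'_j)$ converge to some $m_1\in Z(x(t),K_0+r)$. These curves have bounded length on $F_j(t_j')$, so $i(m_1,m_0)=0$.

Pass to a further subsequence so that $f_j(t_j)$ and the supports of $h_j(t_j')$ have Hausdorff limits. These two limits share a leaf. The closure of that leaf contains the support of a measured lamination $m_2$, and $i(m_0,m_2)=i(m_2,m)=0$. Hence
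$$m\in Z(x(t),K_0+r+3).$$

For large $j$ we also have $d(x(t_j),x(t))\le r$. In view of Lemma 7.3, there is therefore a constant $K=K(r)$ such that neither conclusion can fail for $f_j$ at points $t_j$ along an infinite subsequence. So $f=f_j$ works for large $j$. ∎

**Proof of Theorem 7.1.** We first verify the discs property. Let $\mathcal U$ and $f_i:B^d\to\mathcal{EL}$ be given. Choose a $1$-Lipschitz function $e:\mathcal{EL}\to(0,1]$ such that each ball $B(\lambda,e(\lambda))$ lies in a member of $\mathcal U$. For a large constant $A$, put
$$R_i(t)=A/e(f_i(t)),\qquad x_i(t)=f_i(t)[R_i(t)].$$
The oscillation of $x_i$ is bounded independently of $i$ and $A$. Apply Lemma 7.4 to $x_i$, with $\delta=1/i$, to obtain $f_i'$. For large $A$, conclusion 1 gives
$$\rho(f_i'(t),f_i(t))\le Ca^{-R_i(t)}\le e(f_i(t))/2.$$
Thus $f_i'$ is $\mathcal U$-close to $f_i$.

Suppose that the images of the $f_i'$ are not locally finite. Then $f_i'(t_i)\to\lambda\in\mathcal{EL}$ along a subsequence. Since $e(f_i'(t_i))\le\frac32e(f_i(t_i))$, the numbers $R_i(t_i)$ are bounded. By conclusion 2, measures on the laminations $f_i'(t_i)$ accumulate in a fixed set $Z(o,R)$. By (N2), their limits are supported on the ending lamination $\lambda$. This contradiction proves the discs property.

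Proposition 4.2 gives $\dim\mathcal{EL}\le d$. For the reverse inequality, apply the discs property to a constant sequence. It shows that a map of a disc of dimension at most $d$ can be approximated by one that misses any given compact set.

By local $(d-1)$-connectivity, sufficiently close maps of a $(d-1)$-disc are joined by small homotopies. We can therefore perturb a map $[0,1]^d\to\mathcal{EL}$, one pair of faces at a time, until opposite faces have disjoint images. A sufficiently fine open cover of $\mathcal{EL}$ then pulls back to a cover of the cube in which no member meets two opposite faces. By Lebesgue's covering theorem, this cover has multiplicity at least $d+1$.

So $\dim\mathcal{EL}=d$, and (N1) and (N2) complete the proof. ∎
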